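# A Better-than-2 Approximation for Weighted Nash Social Welfare with Submodular Valuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time $(2-c)$-approximation, for an absolute constant $c>0$, for weighted Nash social welfare with monotone submodular valuations given by value oracles. The best previous ratio, even for equal weights, was $3.56+\varepsilon$. The core of the algorithm is a simple ascending auction. On its own, the auction achieves $2+\varepsilon$ and shows that the configuration LP has integrality gap at most $2$.

## 1. Introduction

A set $M$ of $m$ indivisible items is to be divided among $n$ agents. Agent $i$ has a weight $w_i>0$, with $\sum_i w_i=1$, and a monotone submodular valuation $v_i:2^M\to\mathbb Q_{\ge0}$ given by a value oracle. The goal is to find disjoint bundles $S=(S_i)$ maximizing
$$\mathrm{NSW}(S)=\prod_i v_i(S_i)^{w_i}.$$
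We write $\mathrm{OPT}$ for the maximum.

The *configuration LP* maximizes $\sum_{i,T}w_iy_{i,T}\ln v_i(T)$ over $y\ge0$, subject to $\sum_Ty_{i,T}=1$ for each agent $i$ and $\sum_i\sum_{T\ni j}y_{i,T}\le1$ for each item $j$. Its integrality gap is the supremum of $e^{\mathrm{LP}}/\mathrm{OPT}$.

**Previous results.** For equal weights, Li and Vondrák [LV] gave the first constant ratio, and Garg, Husić, Li, Végh and Vondrák [GHLVV] obtained $4+\varepsilon$. For arbitrary weights, Feng, Hu, Li and Zhang [FHLZ] obtained $233+\varepsilon$.

Bei, Feng, Hu, Li and Zhang [BFHLZ] improved both bounds to $3.56+\varepsilon$. Their algorithm is randomized, runs in time $n^{\mathrm{poly}(1/\varepsilon)}$, and has a computer-assisted analysis. They also showed that the integrality gap lies in $[2^{\ln2},3.45]$. To our knowledge these are the best bounds to date; see the recent account in [CFHLZ]. Any constant ratio below $e/(e-1)$ is NP-hard to achieve [GKK].

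**New results.**

> **Theorem 1.** There is an absolute constant $c>0$ and a deterministic polynomial-time algorithm that, for arbitrary weights and monotone submodular valuations given by value oracles, finds an allocation $S$ with $\mathrm{NSW}(S)\ge \mathrm{OPT}/(2-c)$.

The constant $c$ from our proof is extremely small, and we do not compute it. Almost all of the numerical improvement comes from the following simpler result.

> **Theorem 2.** For every $\varepsilon>0$, a deterministic ascending auction gives a $(2+\varepsilon)$-approximation in time polynomial in the input size and $1/\varepsilon$. Moreover, the integrality gap of the configuration LP is at most $2$.

**Approach.** We neither solve nor round an LP. Each agent keeps a *level* $\theta_i$ and seeks value at least $\theta_i/2$. It bids its marginal values divided by $\theta_i$, with large marginals damped logarithmically. If it falls short and can afford nothing more, the prices certify a bound on the value of every bundle to that agent, and it lowers its level. Prices only rise, so the certificates remain valid. This gives the factor $2$.

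To go below $2$, we perturb the bids so that the analysis can be nearly tight only if the bundles contain redundant items. We then resell such items and resume the auction.

**Credit for ideas.**

- Ascending auctions of this kind go back to Kelso and Crawford [KC]. Marginal-value bids give a factor $2$ for utilitarian welfare in Lehmann, Lehmann and Nisan [LLN] and in the conditional equilibria of Fu, Kleinberg and Lavi [FKL].
- Rising prices, and the treatment of small items linearly and large items logarithmically, are familiar from additive Nash welfare [CG, BKV, FHL].
- Our perturbation is inspired by non-oblivious local search [FW] and the splitting idea of [BFG].
- Our exchange chains resemble the paths used for rounding in [FHLZ].
- Viswanathan [V] exploits near-tightness, by different methods, to beat $e^{1/e}$ for additive valuations and equal weights.

## 2. Preliminaries

Write $v(j\mid S)=v(S\cup\{j\})-v(S)$, $x^+=\max\{x,0\}$, and $p(T)=\sum_{j\in T}p_j$. "Polynomial" refers to $n$, $m$ and the bit length of the weights and values. All constants hidden in $O(\cdot)$ are absolute. Fix a rational $\varepsilon\in(0,1/100]$.

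**Normalization.** We may assume $v_i(\emptyset)=0$. Otherwise, subtract $v_i(\emptyset)$ from $v_i$ and add a new item that contributes this amount additively to $i$ and nothing to anyone else.

Now $\mathrm{OPT}>0$ if and only if there is an injection $\mu$ from agents to items with $v_i(\mu(i))>0$ for all $i$. We test this by bipartite matching and assume it holds. Scale each valuation so that all positive values lie in $[1,e^L]$, for a polynomially bounded integer $L\ge1$.

Replacing $w_i$ by $(1-\xi)w_i+\xi/n$, with $\xi=\varepsilon/(4L)$, changes $\ln\mathrm{NSW}$ by at most $\varepsilon/4$ on every allocation of positive welfare. So, at the cost of a factor $e^{\varepsilon/2}$ in the ratio, we may assume $w_{\min}\ge\varepsilon/(4nL)$. This assumption is used only for the running time.

**Auxiliary functions.** Let
$$\psi(z)=\begin{cases}z,&z\le 3/2,\\ 3/2+\ln(2z/3),&z\ge3/2,\end{cases}\qquad\qquad \chi(y)=\psi(y+\tfrac12)-\tfrac12 .$$
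Both functions are increasing, concave and $1$-Lipschitz. Also $z\psi'(z)\le 3/2$, and $\chi(y)=y$ for $y\le1$.

For $z>0$, let $\sigma(z)=\psi(z)-1-\ln z$, and let $\lambda(z)$ be $\ln z$ clipped to $[-1,1]$. Then $\sigma(z)=z-1-\ln z$ for $z\le 3/2$, and $\sigma(z)=\frac12-\ln\frac32>\frac1{11}$ for $z\ge3/2$. Taylor estimates give
$$\sigma(z)\ge\lambda(z)^2/11\quad(z>0),\qquad\qquad \sigma(z)\ge(1-z)^2/2\quad(0<z\le1).\tag{1}$$

Since $\chi$ is concave with $\chi(0)=0$, it is subadditive on $[0,\infty)$. Hence, for every monotone submodular $u$ and all sets $T,U$,
$$\sum_{j\in T}\chi\big(u(j\mid U)\big)\ \ge\ \chi\big(u(T)-u(U)\big)\ \ge\ \psi(u(T))-\max\{\tfrac12,u(U)\}.\tag{2}$$

## 3. The auction

The auction has a parameter $\delta\in[0,1/100]$. Theorem 2 uses $\delta=0$, in which case the colours below can be ignored.

A *state* consists of levels $\theta_i>0$, prices $p_j\ge0$, and disjoint ordered lists $S_i$ of items. Each listed item $j$ has a colour $\ell(j)\in\{1,2\}$. Put
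$$u_i=v_i/\theta_i,\qquad \beta_i=u_i(S_i).$$
For a list $S$, let $S^\ell$ be its items of colour $\ell$, and let $S_{<j}$ be the items preceding $j$. Agent $i$'s *bid* for placing $j$ after $S$ with colour $\ell$ is
$$b_i(j,\ell\mid S)=w_i\Big[\chi\big(u_i(j\mid S)\big)+\delta\min\{1,u_i(j\mid S^\ell)\}\Big].$$
Deleting items from $S$ or lowering $\theta_i$ can only increase a bid.

The *standing bid* on $j\in S_i$ is $a_j=b_i(j,\ell(j)\mid S_{i,<j})$. An unallocated item has $a_j=0$. A state is *valid* if:

- **(V1)** $p_j\ge a_j$ for every item $j$.
- **(V2)** Every nonempty list $S_i$, without its last item, has $u_i$-value below $0.55$.
- **(V3)** $\psi(u_i(T))\le \frac12+3\varepsilon+p(T)/w_i$ for every agent $i$ and every $T\subseteq M$.

The *deficit* of a valid state is $d=\sum_j(p_j-a_j)\ge0$. Since $\sigma\ge0$, (V3) implies
$$p(T)\ge w_i\big(\ln u_i(T)+\tfrac12-3\varepsilon\big)\qquad\text{for all }i,T.\tag{3}$$

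Agent $i$ is *priced out* if $b_i(j,\ell\mid S_i)\le p_j+\varepsilon w_i/m$ for all $j\in M$ and both colours $\ell$. A valid state is *stable* if every $\beta_i\ge\frac12$ and every agent with $\beta_i<0.55$ is priced out.

The initial state has empty lists, zero prices and $\theta_i=2v_i(M)$. It is valid and has deficit $0$.

> **Auction.** While the state is not stable, perform one of the following steps, and then *update prices* by setting $p_j\leftarrow\max\{p_j,a_j\}$ for all $j$.
>
> **Buy.** Choose $i,j,\ell$ with $\beta_i<0.55$ and $b_i(j,\ell\mid S_i)\ge p_j+\varepsilon w_i/(2m)$. Remove $j$ from its current list, if any (possibly $S_i$ itself). Append it to $S_i$ with colour $\ell$.
>
> **Lower.** Choose a priced-out agent $i$ with $\beta_i<\frac12$. Set $\theta_i\leftarrow\theta_i/(1+\varepsilon)$.

In a valid state that is not stable, at least one step is available.

**Lemma 3.** Each step preserves validity and does not increase the deficit.

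*Proof.* The price update restores (V1). A bought item's new standing bid exceeds its old price, so its contribution to the deficit becomes $0$. All other standing bids weakly increase, so their contributions do not grow.

Deleting an item preserves (V2). Appending occurs only when $\beta_i<0.55$. After a Lower step, $\beta_i<(1+\varepsilon)/2<0.55$. Thus (V2) is preserved.

Raising prices preserves (V3). Just before agent $i$ lowers its level, it is priced out and $\beta_i<\frac12$. So (2) gives, for every $T$,
$$\psi(u_i(T))-\tfrac12\le\sum_{j\in T}\chi(u_i(j\mid S_i))\le p(T)/w_i+\varepsilon .$$
Since $z\psi'(z)\le\frac32$, the step increases the left side by at most $\frac32\ln(1+\varepsilon)\le2\varepsilon$. ∎

Define
$$\gamma_i=\sum_{j\in S_i}\min\big\{1,u_i\big(j\mid S_{i,<j}^{\ell(j)}\big)\big\},\qquad\quad \phi(\beta)=\psi(\beta)+\tfrac1{20}\mathbf 1[\beta>\tfrac32].$$

**Lemma 4.** In a valid state, $a(S_i)\le w_i(\phi(\beta_i)+\delta\gamma_i)$ and $\gamma_i\le2.1$. If $\beta_i\le1$, then $\gamma_i=u_i(S_i^1)+u_i(S_i^2)$.

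*Proof.* The marginals telescope within each colour. This gives the last claim and, with (V2), the bound $\gamma_i\le2\cdot0.55+1$.

Let $X=\sum_{j\in S_i}\chi(u_i(j\mid S_{i,<j}))$. We must show $X\le\phi(\beta_i)$. Since $\chi(y)\le y$, we have $X\le\beta_i$, which suffices if $\beta_i\le\frac32$.

Otherwise, let $\beta'<0.55$ be the value of the list without its last item. Then $X=\beta'+\chi(\beta_i-\beta')$. This expression is nondecreasing in $\beta'$, so $X\le0.55+\chi(\beta_i-0.55)\le\psi(\beta_i)+\frac1{20}$. ∎

The next lemma is stated so that it also covers the algorithm of Section 5.

**Lemma 5.** Consider a sequence of valid states that starts at the initial state. Suppose the deficit stays at most $2$, levels change only by Lower steps, and prices change only by price updates. Then the sequence contains $O(m^2L/(\varepsilon w_{\min}))$ Buy and Lower steps.

*Proof.* Put $x_k=\ln(2v_k(M)/\theta_k)\ge0$. By (3), $p_{\mu(k)}\ge w_k(x_k-L-1)$. By Lemma 4 and $\beta_k\le e^{x_k}/2$, we have $a(S_k)\le w_k(x_k+2)$.

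If $i$ is about to lower its level, then $\beta_i<\frac12$, and so $a(S_i)\le w_i$. Therefore
$$\sum_kw_kx_k-L-1\le p(M)=d+\sum_ka(S_k)\le 4+\sum_{k\ne i}w_kx_k .$$
Hence $w_ix_i\le L+5$, and agent $i$ lowers its level $O(L/(\varepsilon w_i))$ times.

It follows that all standing bids, and thus all prices, are $O(L)$. Each Buy step raises a price by at least $\varepsilon w_{\min}/(2m)$. Since $n\le m$, the bound follows. ∎

## 4. The factor 2

Fix an optimal allocation $(O_i)$ that partitions $M$. For a stable state, define
$$z_i=u_i(O_i),\qquad r_i=\frac{p(O_i)}{w_i}+3\varepsilon-\frac12-\ln z_i,\qquad s_i=\ln(2\beta_i)+\frac12-\phi(\beta_i).$$
The quantities $r_i$ and $s_i$ measure the slack in the analysis. They satisfy
$$r_i\ge\sigma(z_i)\ge0,\qquad\quad s_i\ge\tfrac1{25}\min\{1,\beta_i-\tfrac12\}\ge0.\tag{4}$$
The first bound is (V3). For the second, $s_i$ is concave in $\beta_i$ on $[\frac12,\frac32]$, with endpoint values $0$ and $\ln3-1$. For $\beta_i>\frac32$ it equals $\ln3-1.05>\frac1{25}$.

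Put $R=\sum_iw_ir_i$, $\bar s=\sum_iw_is_i$ and $\bar\gamma=\sum_iw_i\gamma_i$. By definition,
$$R=p(M)+\sum_iw_i\ln\theta_i-\tfrac12+3\varepsilon-\ln\mathrm{OPT}.\tag{5}$$
Lemma 4 gives $p(M)\le d+\sum_iw_i\ln(2\beta_i)+\frac12-\bar s+\delta\bar\gamma$. Substituting this into (5) yields the central inequality:
$$R+\bar s\ \le\ \ln\frac{2\,\mathrm{NSW}(S)}{\mathrm{OPT}}+d+3\varepsilon+\delta\bar\gamma.\tag{6}$$

*Proof of Theorem 2.* Run the auction with $\delta=0$. By Lemmas 3 and 5, it reaches a stable state with $d=0$ after polynomially many steps. (Section 6 addresses arithmetic precision.) By (4) and (6), $\mathrm{NSW}(S)\ge e^{-3\varepsilon}\,\mathrm{OPT}/2$. Including the perturbation of the weights, the ratio is $2e^{3.5\varepsilon}$, and we rescale $\varepsilon$.

For the integrality gap, use the original weights; the auction still terminates. By (3),
$$w_i\ln v_i(T)\le w_i(\ln\theta_i-\tfrac12+3\varepsilon)+p(T)\qquad\text{for all } i,T.$$
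Average over any feasible LP solution and apply (5) and (6). This gives
$$\mathrm{LP}\le R+\ln\mathrm{OPT}\le\ln(2\,\mathrm{NSW}(S))+3\varepsilon\le\ln(2\,\mathrm{OPT})+3\varepsilon.$$
Let $\varepsilon\to0$. ∎

## 5. Going below 2

Let $\eta>0$ be a sufficiently small absolute constant with $1/\eta$ an integer, and set
$$\kappa=\eta^8,\qquad\tau=\eta^9,\qquad\delta=\eta^{10},\qquad\varepsilon=\delta/400 .$$
No constant hidden in $O(\cdot)$ depends on $\eta$.

The plan is as follows. If a stable state is essentially no better than a $2$-approximation, then $R$ and $\bar s$ are tiny. The colour term then forces the two colour classes of a typical list to overlap in value. Selling redundant items lets their owners bid more for the items they keep, which raises $p(M)$ and hence $R$. The auction can undo this only by lowering levels. But small $R$ keeps most levels close to $v_i(O_i)$.

### 5.1 Exchange rounds

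An *exchange round* starts from a stable state. Throughout the round, $S_i,\beta_i,\gamma_i,r_i,s_i$ refer to that starting state. Levels and prices stay fixed until the round ends.

**Setup.** Agent $i$ is initially *open* if $\beta_i<0.55$, and *closed* otherwise. For each open agent set $U_i=S_i$. Call one of its colour classes $K_i$ (kept) and the other $Q_i$ (for sale). For $j\in Q_i$ define
$$g_j=w_i\big[u_i(j\mid S_{i,<j})-u_i(j\mid S_{i,<j}\cup K_i)\big]\in[0,1].$$
Choose the roles of the two classes to maximize $g(Q_i)$. If this maximum is below $w_i/100$, set $Q_i=\emptyset$ and $K_i=S_i$ instead.

For either choice of roles, telescoping gives
$$g(Q_i)/w_i=\sum_{j\in Q_i}u_i(j\mid S_{i,<j})-\beta_i+u_i(K_i).$$
This is at most $u_i(K_i)$, and its sum over the two choices is $\gamma_i-\beta_i$. So every initially open agent satisfies
$$u_i(K_i)\ge\frac1{100},\qquad\quad g(Q_i)\ge w_i\Big(\frac{\gamma_i-\beta_i}2-\frac1{100}\Big).\tag{7}$$

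**Chains.** A *source* is an item $j\in\bigcup_iQ_i$ with $g_j>0$ that has not yet moved in this round. A *chain* removes a source $j_0$ from its list and takes it in hand. It then performs zero or more swaps with distinct agents, followed by one append or one discard. With item $j$ in hand, the moves are:

- **Swap** with a closed agent $i$ that has $u_i(j)\ge1$. Item $j$ replaces the last item of $i$'s list, and that item is taken in hand. The cost is $p_j-w_i\ln u_i(j)$.
- **Append** $j$ to the list of an open agent $i$. With $y=u_i(j\mid U_i)$, the *load* of this move is $w_i\min\{1,y\}$. Its cost is $(p_j-w_i\chi(y))^+$ plus $\kappa$ times the load. Add $j$ to $U_i$. If now $u_i(U_i)\ge0.55$, agent $i$ becomes closed.
- **Discard** $j$, leaving it unallocated. The cost is $p_j$.

Moved items receive colour $1$. Nothing is ever removed from $U_i$, and a closed agent stays closed for the rest of the round. The last item of an agent that closes during the round is always an item that has already moved. Consequently, *the last item of a closed agent is never a source*.

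The *gain* of a chain is $g_{j_0}$, and its cost is the sum of the costs of its moves. All costs are nonnegative, by (3) in the case of swaps. A chain of minimum cost-to-gain ratio can therefore be found by one shortest-path computation per source.

**The round.** Repeatedly execute a chain of minimum ratio until the gain of the round reaches $\tau$. Then update prices. If at some point no chain has ratio at most $1$, the round *fails*.

> **Algorithm.** Run the auction. While the total gain of all rounds is below $\eta^3$, perform an exchange round and resume the auction. Stop if a round fails. Output the best allocation among the stable states reached.

### 5.2 The effect of a round

**Lemma 6.** Suppose a round starts with prices $p$ and deficit $d$, and completes with gain $G$ and cost $C$. Let $T_i$, $p'$ and $d'$ be the resulting lists, prices and deficit. The resulting state is valid, and
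$$u_i(T_i)\ge\tfrac1{100}\ \text{ for all }i,\qquad d'\le d+C,\qquad p'(M)\ge p(M)+G-d .$$

*Proof.* (V1) holds after the price update, and (V3) holds because prices only rise. An open agent's list is contained in $U_i$, whose value is below $0.55$. A closed agent's list, without its last item, has value below $0.55$ when the agent is first closed, and it only shrinks afterwards. This gives (V2).

An initially open agent keeps $K_i$. An initially closed agent either keeps its list or holds an item of $u_i$-value at least $1$. With (7), this gives $u_i(T_i)\ge\frac1{100}$.

Let $a'$ denote the new standing bids. An unmoved item only loses predecessors, so $a'_j\ge a_j$. For a moved item $j$, consider its last move.

- After an append, $a'_j\ge w_i\chi(y)$, since its predecessors lie in the set $U_i$ that defined $y$.
- After a swap, its predecessors have value below $0.55$. So (2) gives $a'_j\ge w_i(\psi(u_i(j))-0.55)\ge w_i\ln u_i(j)$.
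- After a discard, $a'_j=0$.

In each case $(p_j-a'_j)^+$ is at most the cost of that move. Hence $d'\le d+C$.

Finally, suppose an initially open agent $i$ sold the set $Q'\subseteq Q_i$. Its unmoved items $S_i\setminus Q'$ form a prefix of $T_i$, and all their marginals are below $1$. Before the round, the $\chi$-terms of their standing bids summed to
$$w_i\Big(\beta_i-\sum_{j\in Q'}u_i(j\mid S_{i,<j})\Big).$$
Afterwards they sum to
$$w_iu_i(S_i\setminus Q')\ \ge\ w_i\Big(\beta_i-\sum_{j\in Q'}u_i(j\mid S_{i,<j}\cup K_i)\Big),$$
as one sees by adding the items of $Q'$ back in list order. The colour terms do not decrease. So the standing bids on all unmoved items rise by at least $G$ in total, and
$$p'(M)-p(M)\ge\sum_{j\text{ unmoved}}(a'_j-p_j)\ge G-d.\qquad∎$$

**Lemma 7.** In the setting of Lemma 6, suppose the resumed auction ends with levels $\theta_ie^{-\Delta_i}$. Let $R$ and $R''$ be the values of (5) in the starting stable state and the new stable state. Then
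$$G\le R''-R+d+d'+\sum_iw_i\min\{\Delta_i,5\}.$$

*Proof.* Let $p''$ be the final prices. Let $t_i=u_i(T_i)\ge\frac1{100}$, measured at the old level, and let $d_i'=p'(T_i)-a'(T_i)\ge0$.

Applying (3) to the set $T_i$ in the final state gives $p''(T_i)\ge w_i(\ln t_i+\Delta_i)$. Lemma 4 gives $p'(T_i)\le w_i(\psi(t_i)+0.1)+d'_i$. Also $\psi(t)-\ln t<4.7$ for $t\ge\frac1{100}$. Together with $p''\ge p'$, these imply
$$p''(T_i)-p'(T_i)\ge w_i(\Delta_i-5)^+-d'_i .$$
Summing over the disjoint sets $T_i$ and using Lemma 6,
$$p''(M)-p(M)\ge G-d-d'+\sum_iw_i(\Delta_i-5)^+.$$
By (5), $R''-R=p''(M)-p(M)-\sum_iw_i\Delta_i$, and the claim follows. ∎

### 5.3 Tight states have cheap chains

Call a stable state *tight* if $\mathrm{NSW}(S)\le e^{\varepsilon}\,\mathrm{OPT}/2$ and $d\le\delta/100$. In a tight state, (6) gives
$$R+\bar s\le\delta\big(\bar\gamma+\tfrac1{50}\big)\le3\delta.\tag{8}$$

**Lemma 8.** In a tight state, $\sum_{i\text{ open}}g(Q_i)\ge0.06$.

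*Proof.* We claim that every agent satisfies
$$r_i+s_i\ge\delta(1-\gamma_i/2)-O(\delta^2).\tag{9}$$
Put $x=\beta_i-\frac12\ge0$. If $x\ge25\delta$, then $s_i\ge\delta$ by (4), and (9) holds.

Otherwise $\beta_i<0.55$, so $i$ is priced out. Sum the defining inequality over $j\in O_i$ and average over the two colours. For the $\chi$-terms use (2). For the colour terms, submodularity gives
$$\sum_{j\in O_i}\min\{1,u_i(j\mid S_i^\ell)\}\ge\min\{1,z_i\}-u_i(S_i^\ell).$$
We obtain
$$p(O_i)/w_i+\varepsilon\ge\psi(z_i)-\beta_i+\delta\big(\min\{1,z_i\}-\gamma_i/2\big),$$
and therefore
$$r_i\ge\sigma(z_i)-x+\delta\big(\min\{1,z_i\}-\gamma_i/2\big).$$
Now $s_i=\ln(1+2x)-x\ge x-2x^2\ge x-O(\delta^2)$. By (1), $\sigma(z_i)+\delta\min\{1,z_i\}\ge\delta-\delta^2/2$. This proves (9).

Average (9) with weights $w_i$ and compare with (8). We get $\frac32\bar\gamma\ge0.98-O(\delta)$, so $\bar\gamma\ge0.65$.

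By (4), the initially closed agents have total weight at most $500\bar s=O(\delta)$, and $\sum_{i\text{ open}}w_i\beta_i\le\frac12+25\bar s$. Since $\gamma_i\le2.1$, (7) yields
$$\sum_{i\text{ open}}g(Q_i)\ge\frac{0.65-0.5}2-0.01-O(\delta)\ge0.06.\qquad∎$$

Let $o_i$ be an item of $O_i$ with the largest value to $i$, and put $h_i=\max\{1,u_i(o_i)\}$.

**Lemma 9.** In a stable state,
$$p(O_i\setminus\{o_i\})\ \le\ p(O_i)-w_i\ln h_i\ =\ O\big(w_i(1+r_i)\big).$$

*Proof.* The first inequality holds because $p_{o_i}\ge w_i\ln h_i$, by (3) and $p\ge0$.

Greedily split $O_i$ into $k\ge0$ sets with $u_i$-values in $[h_i,2h_i)$ and a remainder of value below $h_i$. By subadditivity, $z_i\le(2k+1)h_i$. By (3), each of the $k$ sets has price at least $w_i(\ln h_i+0.4)$.

If $k\ge1$, it follows that $r_i\ge0.4k-\frac12-\ln(2k+1)$. So in all cases $k=O(1+r_i)$. Finally,
$$p(O_i)/w_i\le r_i+\tfrac12+\ln z_i\le\ln h_i+r_i+\tfrac12+\ln(2k+1).\qquad∎$$

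**Lemma 10.** There is an absolute constant $A$ such that a round started from a tight state does not fail, and every chain it executes has ratio at most $A\kappa$.

*Proof.* Consider a moment between chains when the gain of the round is below $\tau$. Let $\Lambda_i$ be the load placed on agent $i$ so far in the round, and let $\Lambda=\sum_i\Lambda_i$. We show:

$(*)$ If $\Lambda\le\kappa$, then some chain has ratio at most $A\kappa$.

This suffices. A chain of ratio at most $A\kappa$ has load at most $A$ times its gain. So by induction $\Lambda\le A\tau\le\kappa$ at every such moment. Also $A\kappa\le1$, so the round does not fail.

To prove $(*)$, assign an *intended move* to each item $j\in O_i$:

- if $i$ is currently open, append $j$ to $i$;
- if $i$ is closed, $j=o_i$ and $u_i(j)\ge1$, swap with $i$;
- otherwise, discard $j$.

Start at each source and follow the intended moves. An intended swap leads from $o_i$ to the last item of $i$. This successor map is injective, and no source lies in its image. Hence the resulting walks are pairwise disjoint simple paths, and each is a legal chain.

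By Lemma 8, the gains of these chains sum to at least $0.06-\tau\ge0.05$. It therefore suffices to show that all intended moves together cost $O(\kappa)$.

*Closed agents.* For a closed agent $i$, the intended moves of $O_i$ cost $p(O_i)-w_i\ln h_i=O(w_i(1+r_i))$, by Lemma 9. Whether $i$ was closed initially or became closed later,
$$w_i\min\{1,\beta_i-\tfrac12\}+\Lambda_i\ge w_i/20 .$$
By (4), closed agents have total weight at most $500\bar s+20\Lambda$. Their total cost is thus $O(R+\bar s+\Lambda)$.

*Open agents.* An open agent $i$ was priced out at the start of the round, and $U_i\supseteq S_i$. Writing $y_j=u_i(j\mid U_i)$, we therefore have $w_i\chi(y_j)\le p_j+\varepsilon w_i/m$ for every $j$. Using (2) and $\psi(z_i)\ge1+\ln z_i$,
$$\sum_{j\in O_i}\big(p_j-w_i\chi(y_j)\big)^+\le p(O_i)+\varepsilon w_i-w_i\sum_{j\in O_i}\chi(y_j)\le w_i\big(r_i+u_i(U_i)-\tfrac12\big).$$
Here $w_i(u_i(U_i)-\frac12)=w_i(\beta_i-\frac12)+\Lambda_i\le25w_is_i+\Lambda_i$.

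Since $\min\{1,y\}\le\chi(y)$, the loads of these moves sum to at most $w_i+p(O_i\setminus\{o_i\})+\varepsilon w_i$. This is $O(w_i(1+r_i))$ by Lemma 9.

Altogether, the intended moves cost $O(R+\bar s+\Lambda+\kappa(1+R))$. By (8) and $\Lambda\le\kappa$, this is $O(\kappa)$. ∎

### 5.4 Proof of Theorem 1

**Running time.** There are at most $\eta^3/\tau=\eta^{-6}$ rounds, each with at most $m$ chains. The total gain is at most $\eta^3+\tau+1\le2$. Every executed chain costs at most its gain. So, by Lemmas 3 and 6, the deficit stays at most $2$, and Lemma 5 bounds the number of auction steps.

**Approximation ratio.** Suppose for contradiction that every stable state reached has $\mathrm{NSW}(S)\le e^{\varepsilon}\,\mathrm{OPT}/2$.

By induction using Lemmas 3, 6 and 10, every round starts with deficit at most $A\kappa\eta^3=A\eta^{11}\le\delta/100$. Thus every round starts from a tight state, and none fails.

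Number the stable states $0,1,\dots,q$, where $q\le\eta^{-6}$, and indicate the state by a superscript. By (8), $R^k\le3\delta$ for $k<q$. The total cost of all rounds is at most $2A\kappa$, so (6) gives $R^q=O(\kappa)$.

Sum Lemma 7 over the rounds. The $R$-terms telescope, and the deficit terms total $O(q\delta+\kappa)=O(\eta^4)$. Hence
$$\eta^3\le O(\eta^4)+\sum_{k=1}^q\sum_iw_i\min\{\Delta_i^k,5\},\qquad\text{where }\Delta_i^k=\ln z_i^k-\ln z_i^{k-1}\ge0.\tag{10}$$

We claim that
$$\min\{\Delta_i^k,5\}\le\lambda(z_i^k)-\lambda(z_i^{k-1})+55\,(r_i^{k-1}+r_i^k).$$
If both $\ln z_i^{k-1}$ and $\ln z_i^k$ lie in $[-1,1]$, the difference of the $\lambda$-terms equals $\Delta_i^k$. Otherwise that difference is still nonnegative, and one of $r_i^{k-1},r_i^k$ is at least $\frac1{11}$ by (1) and (4). This proves the claim.

The $\lambda$-terms telescope over $k$. By (1), (4) and Cauchy–Schwarz, $\sum_iw_i|\lambda(z_i^k)|\le\sqrt{11R^k}$. So the double sum in (10) is at most
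$$\sqrt{11R^0}+\sqrt{11R^q}+110\sum_{k=0}^qR^k=O\big(\sqrt\kappa+q\delta\big)=O(\eta^4).$$
Then (10) reads $\eta^3\le O(\eta^4)$, which is false for sufficiently small $\eta$.

Some stable state therefore has $\mathrm{NSW}(S)>e^{\varepsilon}\,\mathrm{OPT}/2$. We lose a factor $e^{\varepsilon/2}$ for perturbing the weights. We allow a further factor $e^{\varepsilon/4}$ for comparing the stable states numerically. The final ratio is $2e^{-\varepsilon/4}=2-c$, where $c>0$ is an absolute constant. ∎

## 6. Arithmetic precision

By Lemma 5, all levels are rationals of polynomial bit length, and so are all $\beta_i$ and $g_j$. Each bid has the form $\alpha+w_i\ln\alpha'$ with rationals $\alpha,\alpha'$ of polynomial length. Each price can be stored symbolically as the maximum of polynomially many bids. All these numbers can be evaluated to polynomially many bits.

No exact comparison of logarithms is needed. The Buy threshold is $\varepsilon w_i/(2m)$ and the priced-out threshold is $\varepsilon w_i/m$. So approximate evaluation always certifies either that an agent with $\beta_i<0.55$ may buy or that it is priced out.

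In an exchange round, replace each move's cost by a rational overestimate with error at most $\kappa g_{\min}/(n+1)$, where $g_{\min}$ is the least gain of a source. This increases every chain's ratio by at most $\kappa$, which only increases $A$ by $1$ in Lemma 10. Both algorithms therefore run in polynomial time in the bit model.
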